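\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\begin{document}
\newtheorem{thm}{Theorem}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\rm{(\arabic{enumi})}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\NN}{\mathcal N}
\title[Concurrent normals of convex bodies]
{A power saving for the number of concurrent normals of a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of concurrent normals of a convex body need not
grow linearly with the dimension. There are constants $\alpha<1$ and $C$
such that, for every $n$, some smooth convex body in $\R^n$ has at most
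$Cn^\alpha$ normals through any point.
In the opposite direction, we prove that for $n\geq5$ a generic smooth
convex body has a point on ten normals and an interior point on eight,
and that a smooth convex body symmetric about a line has an interior point
on $2n$ normals.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $K$ be a convex body in $\R^n$. We call $K$ {\it smooth} if its boundary
is a $C^\infty$ hypersurface with positive principal curvatures.
For $y\in\R^n$, let $\NN(K,y)$ be the number of boundary points whose normal
line passes through $y$. An ellipsoid with distinct axes has $2n$ normals
through its center, and a classical conjecture asserts that no body does
with fewer \cite[Problem A3]{CFG}.

\begin{conj}[\bf Concurrent normals] \label{conj} \rm
Every convex body $K\subset\R^n$ has an interior point $y$ with
$\NN(K,y)\geq2n$.
\hfill\qed
\end{conj}

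The conjecture holds for centrally symmetric bodies by Kuiper \cite{Kuiper}.
Heil \cite{Heil79,Heil85} proved it for $n=2,3$ and found a point on six
normals for all $n\geq3$. Pardon \cite{Pardon} proved it for $n=4$ when the
boundary is $C^{1,1}$. Later, Martinez-Maure \cite{MM} and Grebennikov and
Panina \cite{GP} located points on six normals near a given normal.
Polytopes always have a point on $2n+2$ normals \cite{NPS}; see also the
recent account in \cite{Siersma}.
For smooth bodies without symmetry and $n\geq5$, we know of no published
lower bound larger than six.

The problem is one of Lagrangian intersections \cite{DRE}.
The normals of $K$ and the lines through $y$ form two Lagrangian spheres in
the space $T^*S^{n-1}$ of oriented lines, and $\NN(K,y)$ counts their common
points. Our approach resembles the idea by which Iriyeh, Sakai and Tasaki
\cite{IST} computed the Floer homology of two real forms:
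an isometric involution preserving both Lagrangians divides the objects to
be counted into fixed ones and free pairs.
In their setting the involution is a geodesic symmetry, and it fixes every
intersection point. We construct bodies with many reflections such that,
for each $y$, all but a few of the reflections fixing $y$ also fix every
normal through $y$. This leads to our main theorem.

\begin{thm} \label{thm:main}
There are constants $\alpha<1$ and $C$ with the following property.
For every $n\geq2$ there is a smooth convex body $K\subset\R^n$,
arbitrarily $C^\infty$-close to the unit ball, such that
$$
\NN(K,y)\leq Cn^\alpha\qquad\text{for all } y\in\R^n.
$$
The same bound holds for all bodies sufficiently $C^\infty$-close to $K$.
\end{thm}

\begin{cor}
For no $c>0$ does Conjecture \ref{conj} hold in all dimensions with $cn$ in
place of $2n$, even if $K$ is generic and $y$ may lie outside $K$.
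\end{cor}

The same idea gives a lower bound when the fixed set is small.
The symmetry about a line acts on $S^{n-1}$ as a geodesic symmetry, whose
fixed set is an antipodal pair.

\begin{thm} \label{thm:line}
If a smooth convex body $K\subset\R^n$ is symmetric about a line $l$, then
the midpoint of $K\cap l$ lies on at least $2n$ normals.
\end{thm}

Without symmetry, we use the fact that the intersection points themselves
form a cycle wherever a Morse differential vanishes.

\begin{thm} \label{thm:ten}
Let $n\geq5$, and let $K\subset\R^n$ be a smooth convex body such that at no
boundary point do $n-2$ principal curvatures coincide. Then
\begin{enumerate}
\item some point of $\R^n$ lies on at least ten normals of $K$;
\item some interior point of $K$ lies on at least eight normals.
\end{enumerate}
\end{thm}

The hypothesis is open and dense by Thom transversality, since the
coincidence has codimension $\binom{n-1}{2}-1>n-1$.
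If $K$ is $C^2$-close to a ball, every point on more than two normals is
interior. Hence we obtain

\begin{cor}
In $\R^5$, Conjecture \ref{conj} holds for an open dense set of the smooth
bodies near the ball. If $y$ is not required to be interior, it holds for an
open dense set of all smooth bodies.
\end{cor}

\begin{rem} \rm
The exponent $\alpha$ given by our proof is close to $1$, and we have not
computed it. We do not know whether the bound in Theorem \ref{thm:main} can
be replaced by a constant, nor the first dimension in which Conjecture
\ref{conj} fails. In particular, we do not settle the conjecture for all
bodies in $\R^5$.
\end{rem}

Section 2 recalls what we need on multiplicities of critical points.
In Section 3 we introduce functions with many reflections and describe their
free pairs of critical points.
Section 4 gives the basic example, in which three reflections never have
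such pairs of the relevant kind at the same time.
In Section 5 we insert this example into itself repeatedly and prove Theorem
\ref{thm:main}. The last section contains the proofs of Theorems
\ref{thm:line} and \ref{thm:ten}.

\section{Normals and multiplicities}

Let $V$ be a Euclidean space with unit sphere $S(V)$.
For a smooth function $F$ on $S(V)$ and $y\in V$, put
$F_y=F-\langle y,\cdot\rangle$.
If $F$ is the support function of a smooth convex body $K$, then $\NN(K,y)$
is the number of critical points of $F_y$. The eigenvalues of the Hessian of
$F_y$ at $p$ are the principal radii of $K$ minus $F_y(p)$.
For any $F$ and small $t>0$, the function $1+tF$ is the support function of
a smooth convex body $K$, and $\NN(K,ty)$ is the number of critical points
of $F_y$.

The {\it multiplicity} of a zero of a smooth map $g:\R^d\to\R^d$ is the
codimension of the ideal generated by the components of $g$ in the ring of
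germs. It is unchanged when variables are eliminated by the implicit
function theorem. The multiplicity of a critical point is that of the
gradient. For $F_y$, it equals the multiplicity of the corresponding
solution $(p,\mu)$ of the Lagrange system
\begin{equation} \label{eq:lag}
\nabla F(p)-2\mu p=y,\qquad |p|^2=1,
\end{equation}
for any smooth extension of $F$ to $V$.
Let $m(F,y)$ be the total multiplicity of the critical points of $F_y$,
and put $m(F)=\sup_y m(F,y)$.
We use two standard facts of singularity theory
(see \cite{AGV}, \cite{Tougeron} and \cite{Wall}).

\begin{thm} \label{thm:sing}
\begin{enumerate}
\item A zero of $g$ of finite multiplicity $k$ has a neighborhood in which
the zeros of every map sufficiently $C^\infty$-close to $g$ have total
multiplicity at most $k$.
\item {\rm (Tougeron)} Given $d$ and $L$, there are $r$ and an algebraic set
of codimension greater than $L$, in the space of $r$-jets of functions of
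$d$ variables, which contains the jet of every critical point of infinite
multiplicity.
\end{enumerate}
\end{thm}

For large $|y|$ we have $m(F,y)=2$, uniformly for $F$ in a $C^2$-bounded
set. By (1) and compactness, $m(F)$ is therefore finite as soon as every
critical point of every $F_y$ has finite multiplicity, and $m$ is upper
semicontinuous in the $C^\infty$ topology.

We shall meet the system
\begin{equation} \label{eq:pair}
\nu s=0,\qquad s^2=P(\nu),
\end{equation}
where $P(0)\geq0$ and $P$ vanishes to order $k\geq0$ at $0$.
Its solutions with $\nu=0$ have total multiplicity $2+k$.
Indeed, there are two simple solutions if $k=0$. Otherwise there is one, and
its local algebra has the basis $1,\nu,\dots,\nu^k,s$.

\begin{lem} \label{lem:secular}
Let $a_1,\dots,a_q$ be distinct real numbers, $b\in\R^q$, and $P$ a smooth
function on an open interval $I$. The total multiplicity of the solutions
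$(w,\nu)\in\R^q\times I$ of
$$
2(a_i-\nu)w_i=b_i\quad(1\leq i\leq q),\qquad |w|^2=P(\nu)
$$
is at most the total multiplicity of the zeros in $I$ of
$$
\widetilde P(\nu)=P(\nu)\prod_i(a_i-\nu)^2
-\sum_i\frac{b_i^2}{4}\prod_{l\neq i}(a_l-\nu)^2 .
$$
\end{lem}

\noindent
{\bf Proof.}\quad
Away from the $a_i$ we eliminate $w$, and the two multiplicities agree.
A solution with $\nu=a_i$ requires $b_i=0$. Eliminating $w_l$ for $l\neq i$
then leaves $(a_i-\nu)w_i=0$ and $w_i^2=P_1(\nu)$, where $\widetilde P$ is a
unit times $(a_i-\nu)^2P_1$. There is no such solution if $P_1(a_i)<0$.
Otherwise the count for (\ref{eq:pair}) applies.
\hfill\qed

\smallskip

Taking $P=1$, we see that a quadratic form $Q$ on $\R^q$ with simple
eigenvalues satisfies $m(Q)\leq2q$.

\section{Reflections and resonance}

Let $V=X\oplus\R^N$, with coordinates $(x,s_1,\dots,s_N)$, and let $\sigma_j$
be the reflection $s_j\mapsto-s_j$. We consider functions
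$$
F(x,s)=\Phi(x,s_1^2,\dots,s_N^2),
$$
where $\Phi(x,\rho_1,\dots,\rho_N)$ is smooth on $X\times\R^N$, and we put
$\lambda_j=\partial\Phi/\partial\rho_j$.
Let $V_j=\{s_j=0\}$ and let $D_j$ be its closed unit ball.
For $z\in V_j$, define $g_j(z)$ by substituting $\rho_j=1-|z|^2$ in $\Phi$.
Thus $F(z,s_j)=g_j(z)$ on $S(V)$.

\begin{dfn} \rm
We call $F$ a {\it model with $N$ reflections} if
\begin{enumerate}
\item $\lambda_i\neq\lambda_j$ everywhere on $S(V)$ for $i\neq j$;
\item $\nabla g_j:D_j\to V_j$ is an injective immersion for every $j$.
\end{enumerate}
The index $j$ is {\it resonant} at $y\in V$ if $y\in\nabla g_j(D_j)$;
in particular $y_j=0$ in that case.
We write $T(F)$ for the largest number of indices resonant at one point.
\end{dfn}

These notions depend only on the restriction of $F$ to $S(V)$.
The two conditions are open with respect to the $C^2$ topology on $\Phi$.
The sets $\nabla g_j(D_j)$ are compact, so $T$ is upper semicontinuous.

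Let $F$ be a model, and write $y=(y',y_j)$ with $y'\in V_j$.
In terms of $\nu=\mu-\lambda_j$, the system (\ref{eq:lag}) reads
\begin{equation} \label{eq:res}
\nabla g_j(z)-2\nu z=y',\qquad -2\nu s_j=y_j,\qquad s_j^2=1-|z|^2.
\end{equation}
It has a solution with $\nu=0$ exactly when $j$ is resonant at $y$.
In particular, if $y_j=0$ and $j$ is not resonant, then $\sigma_j$ fixes
every critical point of $F_y$.

Suppose that $j$ is resonant. There is a unique $z_j\in D_j$ with
$\nabla g_j(z_j)=y$, and we put $R_j(y)=\sqrt{1-|z_j|^2}$.
Near $(z_j,0)$ the first equation in (\ref{eq:res}) has a unique solution
$z=z(\nu)$. What remains is (\ref{eq:pair}) with
$$
P_j(\nu)=1-|z(\nu)|^2 .
$$
Let $k_j$ be the order of vanishing of $P_j$ at $0$.
The critical points $(z_j,\pm R_j(y))$ contribute $2+k_j$ to $m(F,y)$.
If $R_j(y)=0$, then $k_j\geq1$, and $k_j$ is the multiplicity of $z_j$ as a
critical point of $F_y$ restricted to $S(V_j)$.
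By condition (1), different resonant indices give different critical points.
Hence
\begin{equation} \label{eq:count}
2\,\#\{j\text{ resonant at }y\}
+\#\{j\text{ resonant at }y,\ R_j(y)=0\}\leq m(F,y),
\end{equation}
and $2T(F)\leq m(F)$.

Next we replace each coordinate $s_j$ by a vector.
Let $E_1,\dots,E_N$ be nonzero Euclidean spaces, and put
$$
\widehat V=X\oplus E_1\oplus\dots\oplus E_N,\qquad
\widehat F(x,w)=\Phi(x,|w_1|^2,\dots,|w_N|^2).
$$
Define $\widehat g_j$ on $E_j^\perp$ by the substitution $\rho_j=1-|z|^2$ as
before. A choice of a unit vector in each $E_j$ identifies $V$ with a
subspace of $\widehat V$, which we call a {\it slice}.
Every $y\in\widehat V$ lies in a slice. We use it to define resonance,
$z_j$, $R_j(y)$, $k_j$ and $m(F,y)$; the choice does not matter.

\begin{lem} \label{lem:inflate}
Let $F$ be a model with $m(F)<\infty$.
\begin{enumerate}
\item $\nabla\widehat g_j$ is an injective immersion of the closed unit ball
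of $E_j^\perp$. Its image is the set where $j$ is resonant.
\item The critical set of $\widehat F_y$ is the disjoint union of the spheres
$$
\Sigma_j=\{z_j+w\mid w\in E_j,\ |w|=R_j(y)\}\qquad(j\text{ resonant at }y)
$$
and of further points of total multiplicity $m(F,y)-\sum_j(2+k_j)$, the sum
being over the resonant indices.
\end{enumerate}
\end{lem}

\noindent
{\bf Proof.}\quad
The $E_i$-component of $\nabla\widehat g_j$ is $2(\lambda_i-\lambda_j)w_i$,
and $\lambda_i\neq\lambda_j$. So all preimages of $y$ lie in any slice
containing $y$, where the map is $\nabla g_j$. At a point of a slice, the
Hessian of $\widehat g_j$ is the direct sum of the Hessian of $g_j$ and of
the nonzero scalars $2(\lambda_i-\lambda_j)$ in the directions normal to the
slice. This proves (1).

A critical point of $\widehat F_y$ satisfies $2(\lambda_i-\mu)w_i=y_i$ for
all $i$. By (1), those with $\mu=\lambda_j$ form $\Sigma_j$.
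The others lie in a slice containing $y$. Their Hessians normal to the slice
are the nonzero scalars $2(\lambda_i-\mu)$, so they have the same
multiplicity as in the slice.
\hfill\qed

\section{A model without triple resonance}

For a quadratic form all indices are resonant at $y=0$.
The following deformation removes this coincidence.

\begin{pro} \label{pro:gadget}
There is a smooth family $\Psi_\tau$, $0\leq\tau\leq1$, of models with three
reflections on $\R^8\oplus\R^3$ such that
\begin{enumerate}
\item $\Psi_0$ is a quadratic form with simple eigenvalues;
\item $T(\Psi_1)\leq2$;
\item $\sup_\tau m(\Psi_\tau)<\infty$.
\end{enumerate}
\end{pro}

\noindent
{\bf Proof.}\quad
Write the points of $\R^8$ as $(x,u_1,u_2,u_3)$ with $x,u_c\in\R^2$, and put
$r_c=|u_c|^2+s_c^2$ for $c=1,2,3$.
Let $\psi(t)=3\arctan t$. Choose a smooth $\beta:\R\to[0,1]$ which equals $1$
near $0$ and vanishes on $[1/4,\infty)$. For $\eta,\delta>0$ consider
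\begin{equation} \label{eq:gadget}
2x_1x_2-r_1+r_3+\tau\eta\,\psi(x_1/\eta)\,\beta(x_1^2+r_1+r_3)
+\delta\sum_{c=1}^3\langle u_c,x\rangle .
\end{equation}
The term containing $\psi$ is a small but steep step. It pushes a saddle
point out through the boundary of a disc, as in the construction of
submersions on open manifolds (cf.\ \cite{Gromov}).

{\it Step 1. For small $\eta$ and all $\delta>0$, these functions are models.}
We have $(\lambda_1,\lambda_2,\lambda_3)=(-1,0,1)+O(\eta)$, which gives the
first condition. Fix $c$, and let $v$ denote the variables $u_{c'},s_{c'}$
with $c'\neq c$. The substitution defining $g_c$ gives
$r_c=1-|x|^2-|v|^2$. Hence
$$
g_c=\Gamma_c(x,v)+\delta\sum_{c'=1}^3\langle u_{c'},x\rangle,
$$
where $\Gamma_c$ does not depend on $u_c$.
Derivatives in $v$ do not act on $\psi$. So for fixed $x$ the map
$v\mapsto\nabla_v\Gamma_c(x,v)$ is $O(\eta)$-close in $C^1$ to a fixed linear
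isomorphism, uniformly in $x$ and $\tau$. For small $\eta$ it is therefore an
injective immersion of the ball $|v|^2\leq1-|x|^2$.
Now $\nabla_{u_c}g_c=\delta x$ determines $x$, then $\nabla_vg_c$ determines
$v$, and then $\nabla_xg_c$ determines $u_c$.
The Jacobian is triangular in the same way, and the second condition follows.

{\it Step 2. For $\tau=1$, $\delta=0$ and small $\eta$, the three sets
$\nabla g_c(D_c)$ have no common point.}
All $u$- and $s$-components of a common point vanish.
Since $\nabla_v\Gamma_c(x,0)=0$, Step 1 shows that $v=0$ at its preimages.
So the common point is a vector $\xi\in\R^2$, and there are points
$x^{(1)},x^{(2)},x^{(3)}$ of the unit disc with
$\xi=\nabla_x\Gamma_c(x^{(c)},0)$, where
\begin{align*}
\Gamma_1(x,0)&=(x_1+x_2)^2-1+\eta\,\psi(x_1/\eta)\,\beta(1-x_2^2),\\
\Gamma_2(x,0)&=2x_1x_2+\eta\,\psi(x_1/\eta)\,\beta(x_1^2),\\
\Gamma_3(x,0)&=1-(x_1-x_2)^2+\eta\,\psi(x_1/\eta)\,\beta(1-x_2^2).
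\end{align*}
Suppose that this happens along a sequence $\eta\to0$.
Let $\kappa_c\geq0$ be the value at $x^{(c)}$ of $\psi'(x_1/\eta)$ times the
factor $\beta$ in $\Gamma_c$.
Pass to a subsequence along which $\xi$, $x^{(c)}$ and $\kappa_c$ converge.
The limits satisfy
\begin{align*}
\xi_1-\xi_2&=\kappa_1,& \xi_2&=2\bigl(x^{(1)}_1+x^{(1)}_2\bigr),\\
\xi_1&=2x^{(2)}_2+\kappa_2,& \xi_2&=2x^{(2)}_1,\\
\xi_1+\xi_2&=\kappa_3,& \xi_2&=2\bigl(x^{(3)}_1-x^{(3)}_2\bigr).
\end{align*}
Moreover $\kappa_c>0$ implies $x^{(c)}_1=0$, because $\psi'$ tends to $0$ at
infinity. For $c=1,3$ it also implies $|x^{(c)}_2|\geq\sqrt3/2$.

If $\kappa_1>0$ or $\kappa_3>0$, then $|\xi_2|\geq\sqrt3$.
Hence $x^{(2)}_1\neq0$, so $\kappa_2=0$ and $|\xi|=2|x^{(2)}|\leq2$.
But $\xi_1\geq|\xi_2|$ gives $|\xi|^2\geq6$, a contradiction.

Thus $\kappa_1=\kappa_3=0$ and the limit of $\xi$ is $0$.
For $c=1,3$ the limit points then satisfy $|x^{(c)}_1|=|x^{(c)}_2|$, so that
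$(x^{(c)}_2)^2\leq1/2$.
Consequently, far out in the sequence, $\beta(1-x_2^2)$ vanishes near
$x^{(1)}$ and $x^{(3)}$. For these $\eta$ we have $\xi_1=\xi_2$ and
$\xi_1=-\xi_2$ exactly, that is, $\xi=0$.
The equations for $\Gamma_2$ now give $x^{(2)}_1=0$ and
$0=\xi_1=2x^{(2)}_2+3\geq1$, which is impossible.

We fix such an $\eta$. By compactness the conclusion of Step 2 persists for
small $\delta>0$, and we fix such a $\delta$.

{\it Step 3. Finite multiplicities.}
Being a model and property (2) survive small perturbations.
First add to (\ref{eq:gadget}) a small quadratic form, even in each $s_c$,
so that (1) holds. Then add a small term $\tau\,\Xi(\tau,x,u,s_1^2,s_2^2,s_3^2)$.
For $J\subset\{1,2,3\}$, let $S_J$ be the part of the unit sphere on which
$s_c=0$ exactly for $c\in J$. On $S_J$ the squares $s_c^2$ with $c\notin J$
can serve as local coordinates, so for $\tau>0$ the added term realizes
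arbitrary jets. By Theorem \ref{thm:sing} (2) and Thom transversality with
parameters $(\tau,y)$, we can choose $\Xi$ so that the critical points of
$(\Psi_\tau)_y|_{S_J}$ have finite multiplicity for all $J$, $y$ and
$\tau>0$.

Let $p\in S_J$ be a critical point of $(\Psi_\tau)_y$ on the whole sphere.
The Hessian in the normal direction $s_c$, $c\in J$, is $2(\lambda_c-\mu)$,
and at most one of these numbers vanishes.
If none does, $p$ has the same multiplicity as on $S_J$.
If $\lambda_j=\mu$ with $j\in J$, then by Section 3 the multiplicity of $p$
is $2+k_j$, and $k_j$ is its multiplicity on $S_J$.
So $m(\Psi_\tau)<\infty$ for $\tau>0$, while $m(\Psi_0)\leq22$.
Upper semicontinuity gives (3).
\hfill\qed

\section{Calculation of the number of normals}

We now insert small functions into the spaces $E_j$ of Section 3.
Let $E=X'\oplus\R^{N'}$, and let $B$ be a function on $E$ of the form
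considered there. Put $B^R(p)=R^{-2}B(Rp)$. We call $B$ a
{\it block of size $M$}, where $M\geq2\dim E$, if
\begin{enumerate}
\item near $0$, $B$ is a quadratic form with simple eigenvalues;
\item for $0<R\leq1$, $B^R$ is a model and $m(B^R)\leq M$.
\end{enumerate}
Two kinds of blocks will be used. The {\it plain block}
$\sum_{a=1}^q a\,s_a^2$ on $\R^q$ has $q$ reflections and size $2q$.
For the second kind, choose a smooth $\theta:\R\to[0,1]$ which equals $0$ on
$(-\infty,1/2]$ and $1$ on $[1,\infty)$. For $r>0$ put
$$
B_{[r]}(w)=|w|^2\,\Psi_{\theta(|w|^2/r^2)}(w/|w|),\qquad w\in\R^8\oplus\R^3 .
$$
By Proposition \ref{pro:gadget}, this is a block with three reflections.
Its size is an integer $M_0\geq22$ which {\it does not depend on $r$}.

Let $F$ be a model with $m(F)<\infty$, and let $B_j$ be a block on $E_j$ for
$j=1,\dots,N$. On $\widehat V$ we define
$$
F^\e=\widehat F+\e\sum_jB_j(w_j).
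$$
Its reflections are those of the blocks. We index them by pairs $(j,c)$.

\begin{lem} \label{lem:model}
For small $\e>0$, $F^\e$ is a model.
\end{lem}

\noindent
{\bf Proof.}\quad
We have $\lambda_{jc}=\lambda_j+\e\lambda'_{jc}$, where the $\lambda'_{jc}$
belong to $B_j$. For fixed $j$, the latter are pairwise distinct at every
point of the unit ball of $E_j$. This gives the first condition.

Write a point of $D_{jc}$ as $(z,z')$, with $z\in E_j^\perp$ and $z'\in E_j$.
Let $\gamma_{jc}(z',R^2)$ be obtained from $B_j$ by substituting
$R^2-|z'|^2$ for $s_c^2$. Then
$$
g_{jc}(z,z')=\widehat g_j(z)+\e\sum_{i\neq j}B_i(w_i)
+\e\,\gamma_{jc}(z',1-|z|^2).
$$
As $\e\to0$, we have convergence in $C^1(D_{jc})$:
\begin{equation} \label{eq:limit}
\bigl(\nabla_zg_{jc},\ \e^{-1}\nabla_{z'}g_{jc}\bigr)\longrightarrow
\bigl(\nabla\widehat g_j(z),\ \nabla_{z'}\gamma_{jc}(z',1-|z|^2)\bigr).
\end{equation}
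The first component of the limit is an injective immersion in $z$ by Lemma
\ref{lem:inflate}. For fixed $z$ and $R^2=1-|z|^2$, the second is an
injective immersion of the ball $|z'|\leq R$, since $B_j^R$ is a model.
For $R=0$ its derivative is invertible because the eigenvalues of $B_j$ at
$0$ are simple. So the limit is an injective immersion of a compact ball, and
this property is $C^1$-open.
\hfill\qed

\begin{pro}[Multiplicity] \label{pro:mult}
If all the blocks have size at most $M$, then for small $\e>0$
$$
m(F^\e)\leq m(F)+(M-2)\,T(F).
$$
\end{pro}

\noindent
{\bf Proof.}\quad
It suffices to prove the bound for $m(F^\e,y^\e)$ along a subsequence of any
sequence with $\e\to0$ and $y^\e\to y$.
The critical points of $F^\e_{y^\e}$ accumulate on the critical set of
$\widehat F_y$, which is described in Lemma \ref{lem:inflate}.
By Theorem \ref{thm:sing} (1), those which stay away from the spheres
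$\Sigma_j$ have total multiplicity at most $m(F,y)-\sum_j(2+k_j)$.
We shall show that those near $\Sigma_j$ have total multiplicity at most
$M+k_j$, which implies the proposition.

On the sphere we may replace $\widehat F$ by $\widehat g_j(z)$,
$z\in E_j^\perp$. Near $\Sigma_j$ the Lagrange multiplier $\nu$ then tends to
$0$. The Hessian of $\widehat g_j$ at $z_j$ is invertible, so we can solve
the $E_j^\perp$-part of the Lagrange system for $z$ as a function of $\nu$ on
a fixed interval around $0$. What remains is
\begin{equation} \label{eq:inner}
\e\nabla B_j(w)-2\nu w=y^\e_j,\qquad |w|^2=P^\e(\nu)\qquad(w\in E_j),
\end{equation}
where $y^\e_j\to0$ and $P^\e\to P_j$ in $C^\infty$.

Suppose first that $R=R_j(y)>0$. Put $\omega=\e+|y^\e_j|$ and
$\nu=\omega\nu'$. Along a subsequence, $\e/\omega\to a$ and
$y_j^\e/\omega\to b$, with $a+|b|=1$.
Since $|w|\to R$, the values of $\nu'$ at the solutions stay bounded.
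After division of its first equation by $\omega$, the system
(\ref{eq:inner}) converges to the Lagrange system of
$aB_j-\langle b,\cdot\rangle$ on the sphere of radius $R$.
The latter has total multiplicity at most $m(B_j^R)\leq M$ if $a>0$, and $2$
if $a=0$. Theorem \ref{thm:sing} (1) gives the bound.

Suppose next that $R_j(y)=0$. Then $w\to0$, so we may assume that $B_j$ is a
quadratic form with simple eigenvalues $a_1,\dots,a_q$, where $2q\leq M$.
Apply Lemma \ref{lem:secular} with the numbers $\e a_i$ and the function
$P^\e$. The resulting function $\widetilde P$ converges in $C^\infty$ to
$\nu^{2q}P_j(\nu)$. Hence its derivative of order $2q+k_j$ has no zero on a
fixed interval around $0$ when $\e$ is small.
By Rolle's theorem, $\widetilde P$ has at most $2q+k_j$ zeros there, counted
with multiplicity.
\hfill\qed

\smallskip

The next proposition is the source of the saving. A resonant index
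contributes at least two to $m(F)$ and passes its resonance to at most two
of its three successors. The exception occurs when $R_j$ is small, and then
it contributes at least three.

\begin{pro}[Resonance] \label{pro:res}
There is $r>0$ such that, if $B_j=B_{[r]}$ for all $j$, then
$T(F^\e)\leq m(F)$ for small $\e>0$.
\end{pro}

\noindent
{\bf Proof.}\quad
The set on which $j$ is resonant is compact, and $R_j$ is continuous on it.
By (\ref{eq:count}) and compactness, there is $r>0$ such that for all $y$
\begin{equation} \label{eq:countr}
2\,\#\{j\text{ resonant at }y\}
+\#\{j\text{ resonant at }y,\ R_j(y)\leq r\}\leq m(F).
\end{equation}
Suppose that a fixed nonempty set $\mathcal A$ of pairs $(j,c)$ is resonant
for $F^\e$ at points $y^\e$, along a sequence $\e\to0$.
By (\ref{eq:limit}), $y^\e$ is bounded, and so is $y^\e_j/\e$ for each $j$
occurring in $\mathcal A$. Pass to a subsequence with $y^\e\to y$ and
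$y_j^\e/\e\to b_j$ for these $j$.

Let $(j,c)\in\mathcal A$. In the limit, $y=\nabla\widehat g_j(z)$ for some
$z$ in the unit ball. Hence $j$ is resonant at $y$, and $z=z_j$ does not
depend on $c$. With $R=R_j(y)$, we also have
$b_j=\nabla_{z'}\gamma_{jc}(z',R^2)$ for some $z'$ with $|z'|\leq R$.
If $R>r$, then $B_j^R=\Psi_1$ on the unit sphere, and the last equation says
that $c$ is resonant for $\Psi_1$ at $b_j/R$.
This is possible for at most two values of $c$.
If $R\leq r$, there are at most three values of $c$.
Thus $\#\mathcal A\leq m(F)$ by (\ref{eq:countr}).
\hfill\qed

\smallskip

\noindent
{\bf Proof of Theorem \ref{thm:main}.}\quad
We construct models $F_\ell$ on $X_\ell\oplus\R^{N_\ell}$, starting from
$F_0=s_1^2+2s_2^2$, for which $X_0=0$, $N_0=2$ and $m(F_0)\leq4$.

Given $F_\ell$, insert the block $B_{[r]}$ of Proposition \ref{pro:res} at
every index. Since $2T(F_\ell)\leq m(F_\ell)$, the resulting model $F'$
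satisfies
$$
m(F')\leq\frac{M_0}{2}\,m(F_\ell),\qquad T(F')\leq m(F_\ell).
$$
Then insert the plain block on $\R^{M_0}$ at every index of $F'$, and call
the result $F_{\ell+1}$. By Proposition \ref{pro:mult},
$$
m(F_{\ell+1})\leq m(F')+(2M_0-2)\,T(F')\leq\frac{5M_0}{2}\,m(F_\ell).
$$
On the other hand, $N_{\ell+1}=3M_0N_\ell$ and
$\dim X_{\ell+1}=\dim X_\ell+8N_\ell$. Hence $\dim X_\ell\leq N_\ell$ and
$$
m(F_\ell)\leq4N_\ell^{\alpha},\qquad
\alpha=\frac{\log(5M_0/2)}{\log(3M_0)}<1 .
$$

Given $n\geq2$, take the largest $\ell$ with $\dim X_\ell+N_\ell\leq n$.
Then $n<2N_{\ell+1}=6M_0N_\ell$, so $n-\dim X_\ell$ is a sum of $N_\ell$
integers between $1$ and $6M_0$. Inserting plain blocks of these dimensions
into $F_\ell$, we obtain a function $F$ on $S^{n-1}$ with
$$
m(F)\leq(1+6M_0)\,m(F_\ell)\leq4(1+6M_0)\,n^\alpha .
$$
For small $t>0$, the body with support function $1+tF$ is as required.
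The last assertion follows from the upper semicontinuity of $m$.
\hfill\qed

\section{Lower bounds for the number of normals}

In this section $h$ is the support function of $K$, and $d=n-1$.

\smallskip

\noindent
{\bf Proof of Theorem \ref{thm:line}.}\quad
Place the origin at the midpoint of $K\cap l$, and let $e$ be a unit vector
along $l$. Then $h$ is invariant under the geodesic symmetry $s_e$ of $S^d$.
The fixed points $\pm e$ are critical, and they have the same value $c$.
We may assume that $h$ has finitely many critical points.
Let $k_-$, $k_0$ and $k_+$ be the numbers of free pairs of critical points
with values below, equal to and above $c$.

We use the Krasnoselskii genus of compact invariant sets on which $s_e$ acts
freely (see \cite{Rabinowitz}). By Lusternik--Schnirelmann theory, for
$\e>0$ the sets $\{h\leq c-\e\}$ and $\{h\geq c+\e\}$ have genus at most
$k_-$ and $k_+$. The free pairs on the level $c$ have an invariant open
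neighborhood $U$ whose closure has genus at most $k_0$.

Let $\phi_t$ be the downward gradient flow of $h$, and let
$S=S^d\cap e^\perp$. Each $p\in S\setminus U$ satisfies $h(\phi_1p)<c$ or
$h(\phi_{-1}p)>c$. By compactness, for some $\e>0$ the set $S$ is covered by
$\overline U$, $\phi_1^{-1}\{h\leq c-\e\}$ and
$\phi_{-1}^{-1}\{h\geq c+\e\}$. Since $s_e$ is the antipodal map on $S$, the
genus of $S$ is $n-1$. Subadditivity gives $k_-+k_0+k_+\geq n-1$.
Together with $\pm e$, we have at least $2n$ critical points.
\hfill\qed

\smallskip

We turn to Theorem \ref{thm:ten}. Like Pardon \cite{Pardon}, we assume that
there are few normals and contradict the absence of a retraction of a ball
onto its boundary. In place of a retraction we use families of $0$-cycles.

Identify finite subsets of $S^d$ with elements of the free $\Z_2$-module
$\Z_2[S^d]$. A family $L(y)$ of subsets of bounded cardinality is
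{\it continuous} if the following holds: whenever $y_i\to y$ and the points
of $L(y_i)$ are numbered so that each of them converges, the sum of the
limits in $\Z_2[S^d]$ is $L(y)$.

\begin{lem} \label{lem:antipodal}
Let a convex body $D\subset\R^{d+1}$ be the union of closed sets $A$ and $A'$
with $\partial D\subset A$. Let $L$ and $H$ be continuous families of sets of
odd cardinality on $A$ and $A'$, respectively. Assume that there are no
$y_i\in A\cap A'$, $a_i\in L(y_i)$ and $b_i\in H(y_i)$ with
$\lim a_i=\lim b_i$. If $L(y)$ is a single point for $y\in\partial D$, then
$L:\partial D\to S^d$ has even degree.
\end{lem}

\noindent
{\bf Proof.}\quad
For $y\in A\cap A'$ and $0\leq t\leq1$, put
$$
Z(y,t)=\sum_{a\in L(y),\ b\in H(y)}
\left[\frac{(1-t)a-tb}{|(1-t)a-tb|}\right].
$$
The sum is bilinear in $L$ and $H$, and the points $a$ and $b$ stay apart.
So $Z$ is a continuous family. Since the cardinalities are odd, $Z(y,0)=L(y)$
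and $Z(y,1)$ is the antipodal image of $H(y)$. Thus $Z$ extends to a
continuous map on the compact set
$$
Y=(A\times\{0\})\cup((A\cap A')\times[0,1])\cup(A'\times\{1\}).
$$
By the Dold--Thom theorem \cite{DT}, the odd component of $\Z_2[S^d]$ is a
$K(\Z_2,d)$, whose fundamental class $u$ restricts to the generator of
$H^d(S^d;\Z_2)$. The fibers of $Y\to D$ are points or intervals, so
$\check H^d(Y;\Z_2)=0$ by the Vietoris--Begle theorem.
Hence $Z^*u=0$. Restricting to $\partial D\times\{0\}$ gives the assertion.
\hfill\qed

\smallskip

For an isolated critical point $p$ of a function on $S^d$, let
$C_p(t)=\sum_jc_j(p)t^j$ be the Poincar\'e polynomial of its critical groups
over $\Z_2$. We use the following facts from \cite[Chapter I]{Chang} and
\cite{CZ}.
\begin{enumerate}
\item If the Hessian has index $i$ and nullity $k$, then either $C_p=t^i$, or
$C_p=t^{i+k}$, or only exponents strictly between $i$ and $i+k$ occur.
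The point $p$ is a local minimum if and only if $c_0(p)\neq0$, and a local
maximum if and only if $c_d(p)\neq0$.
\item If there are finitely many critical points, then
$$
\sum_pC_p(t)=1+t^d+(1+t)\sum_{k=0}^{d-1}r_kt^k,\qquad r_k\geq0 .
$$
\item After a small perturbation with finitely many critical points, the sum
of $C_{p'}$ over the critical points $p'$ near $p$ is
$C_p+(1+t)\sum_kq_k(p)t^k$, with $q_k(p)\geq0$.
\end{enumerate}
For a Morse function, $r_k$ is the rank of the Morse differential from degree
$k+1$ to degree $k$, and there are $2+2\sum_kr_k$ critical points.

\smallskip

\noindent
{\bf Proof of Theorem \ref{thm:ten}.}\quad
Let $\Omega$ be an open set on which $\NN(K,y)\leq9$, and let
$D\subset\Omega$ be a convex body. Write $r_k(y)$ for the numbers in (2)
belonging to $h_y$. For $y'$ near $y$, (3) gives
$r_k(y')=r_k(y)+\sum_pq_k(p)$. Hence the sets
$$
A_k=\{y\in D\mid r_k(y)=0\}
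$$
are closed. By Sard's theorem there are points $y'$ arbitrarily near $y$ with
$\NN(K,y')\geq2+2\sum_kr_k(y)$.
For $y\in A_k$ define the elements
$$
L_k(y)=\sum_p\sum_{j\leq k}c_j(p)[p],\qquad
H_k(y)=\sum_p\sum_{j>k}c_j(p)[p]
$$
of $\Z_2[S^d]$. They have odd cardinality by (2). They are continuous on
$A_k$ by (3), since all $q_k(p)$ vanish for $y,y'\in A_k$.
By (2), $L_0=L_1$ on $A_0\cap A_1$ and $H_{d-2}=H_{d-1}$ on
$A_{d-2}\cap A_{d-1}$. So we obtain continuous families $L$ on $A_0\cup A_1$
and $H$ on $A'=A_{d-2}\cup A_{d-1}$.

We check that $L$ and $H$ stay apart. Suppose that $y_i\to y$, and that
$a_i\in L(y_i)$ and $b_i\in H(y_i)$ both tend to $p$.
If a subsequence of the $h_{y_i}$ has local minima tending to $p$, then the
Hessian of $h_y$ at $p$ has index $0$.
Otherwise, for large $i$, we have $y_i\in A_1$ and $c_1(a_i)\neq0$.
In (3) we then have $q_0(p)=q_1(p)=0$, so $c_1(p)\neq0$.
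By (1), in all cases either the index is $0$, or it is $1$ and $C_p=t$.
Symmetrically, either the coindex is $0$, or it is $1$ and $C_p=t^{d-1}$.
As $d\geq4$, the two second alternatives exclude each other.
So the nullity is at least $d-1=n-2$, contrary to the hypothesis on the
principal curvatures.

Suppose that the first assertion of the theorem fails.
Take $\Omega=\R^n$, and let $D$ be a large ball.
The four distinct degrees $0$, $1$, $d-2$, $d-1$ cannot all have $r_k(y)>0$.
Hence $D=A\cup A'$ with $A=A_0\cup A_1$.
For $y\in\partial D$, the function $h_y$ has two nondegenerate critical
points, and $L(y)$ is its minimum point, which is close to $y/|y|$.
So $L|_{\partial D}$ has degree one, contradicting Lemma \ref{lem:antipodal}.

Suppose that the second assertion fails. Take $\Omega$ to be the interior of
$K$, and let $D$ be the smooth body with support function $h-\delta$ for a
small $\delta>0$. Now $r_0$, $r_{d-2}$ and $r_{d-1}$ cannot all be positive,
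so $D=A\cup A'$ with $A=A_0\cup\partial D$.
For $y\in A$, the function $h_y$ has a unique global minimum point, and we
take this point as $L(y)$. It depends continuously on $y$, and it stays apart
from $H$ by the argument above. On $\partial D$ it is the Gauss map of $D$,
which has degree one. This again contradicts Lemma \ref{lem:antipodal}.
\hfill\qed

\end{document}
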